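\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\bf C}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cX}{{\cal X}_{10}}
\newcommand{\cJ}{{\cal J}_{10}}
\newcommand{\cA}{{\cal A}_{10}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cO}{{\cal O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ad}{ad}
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\pt}[1]{\medskip\noindent{\bf (#1)}\ }
\newcommand{\pf}{\smallskip\noindent{\bf Proof.}\ }
\newcommand{\qed}{{\bf q.e.d.}}

\begin{document}
\title{Syzygies of $G(3,6)$ and the fiber of the Griffiths map
for Fano threefolds of genus 6}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof that the general fiber of the intermediate
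jacobian map for non-hyperelliptic Fano threefolds of genus $6$ is the
union of exactly two irreducible surfaces. The fiber is one birational
orbit: conic transformations sweep out each surface, and line
transformations exchange the two. Iliev stated this in 1995. The absence
of further components was later restated as a conjecture by Debarre,
Iliev and Manivel. Our main observation is that the differential of the
period map is the multiplication in an Artinian reduction of the
Grassmannian $G(3,6)$, and that the syzygies of this ring determine the
reduction.
\end{abstract}

\noindent{\sc Contents.}

\smallskip
\begin{tabular}{ll}
I. & Introduction\\
A. & Lagrangian subspaces, the fourfold $W$, and the moduli space $\cX$\\
L. & Line transformations\\
C. & Conic transformations\\
S. & Syzygies\\
P. & Periods\\
F. & The fiber of the Griffiths map
\end{tabular}

\sect{I. Introduction.}

\pt{I.0} {\it The threefold $X_{10}$ and its birational orbit.}

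We work over $\CC$. Let $\cX$ be the moduli space of smooth threefolds
$X=G(2,5)\cap\PP^7\cap Q$, where $Q$ is a quadric. The Picard group of
$X$ is generated by $H=-K_X$, and $H^3=h^{2,1}(X)=10$. The Griffiths map
$j:\cX\to\cA$ sends $X$ to its principally polarized intermediate
jacobian. Write $\cJ$ for its image, and $Orb_{bir}(X)$ for the set of
members of $\cX$ birational to $X$.

The main theorem of Iliev [I, (F.6)] asserts that the general fiber of
$j$ is a birational orbit and consists of two irreducible surfaces $F$
and $\overline F$. The systems $|3H-4c|$, for conics $c$, move a
threefold inside its surface. The systems $|2H-3l|$, for lines $l$, move
it to the other surface. We prove this theorem; the full statement is
(F.3).

One clause needs a correction. According to [I], a general pair of
members of $F$ is related by a {\it unique} conic. In fact there are
exactly two such conics, exchanged by the natural involution on conics.
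That involutive conics give the same threefold was noticed in [DIM].

\pt{I.1} {\it Earlier work.}

The two transformations go back to Khashin (see [DIM, \S1]). In [I] they
are built from flops and extremal contractions. The components of the
fiber are counted there on nodal threefolds, by means of Prym varieties
and theorems of Friedman--Smith and Verra. To pass from the nodal fiber
to the general one requires a properness statement which [I] does not
prove. Accordingly, Debarre, Iliev and Manivel [DIM] show that $F$ and
$\overline F$ are components of the fiber, and conjecture that there are
no others.

Iliev--Manivel [IM] and Debarre--Kuznetsov [DK1] attach to $X$ a
Lagrangian subspace $A\subset\wedge^3\CC^6$. Threefolds with equal or
dual Lagrangians are birational [DK1] and have the same jacobian, which
is also the jacobian of a fivefold attached to $A$ [DK3]. The paper
[DK3] also describes the line transformation in terms of $A$. It records
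the conjecture in the form: the general jacobian determines $A$ up to
duality. An analogue for Kuznetsov components is proved in [JLLZ]. We
know of no earlier complete proof of the conjecture itself.

\pt{I.2} {\it Structure of the paper.}

Section A fixes the notation. There $A$ determines two surfaces of
threefolds, which will be $F$ and $\overline F$. The proof is the circle
of inclusions
\[
F\cup\overline F\ \subset\ Orb_{bir}(X)\ \subset\ j^{-1}(j(X))
\ \subset\ F\cup\overline F .
\]
The middle one is the argument of Clemens--Griffiths.

{\bf Step (i)} gives the first inclusion (sections L and C). We check by
linear algebra that two of these threefolds have a common projection
from lines or from conics. A reflection in a lattice of rank $2$ then
identifies the linear systems.

{\bf Step (ii)} gives the last inclusion. The conormal space of $\cJ$ at
$j(X)$ is a space of quadrics in $10$ variables. In section P we show
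that it consists of the $35$ Pl\"ucker quadrics of $G(3,6)$, restricted
to $A$. In section S we show that these restricted quadrics determine
$A$ up to $\Aut G(3,6)$. This group has two components, and that is why
the fiber has two.

The proof uses no Mori theory, nodal threefolds, Prym varieties or
Abel--Jacobi maps.

\pt{I.3} {\it Remarks.}

{\bf (a).} Besides textbook results, we quote the Lagrangian dictionary
(A.2), a few classical facts on $G(2,5)$ and its sections, and
Beauville's theorem that the general $j(X)$ is not a product of
jacobians of curves. None of these compares the periods or the
birational types of two different threefolds.

{\bf (b).} Deducing a generic Torelli theorem from the differential of
the period map is the method of Carlson--Griffiths [CaG] and Donagi [D].
The residue calculus is due to Griffiths; see [Gr] for a general ambient
variety. The idea that the syzygies of an Artinian Gorenstein ring can
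reveal a homogeneous variety comes from work of Mukai and of
Ranestad--Schreyer [RS]. Lemma (A.4) is classical symplectic algebra
(compare [DK1, Appendix C]). The conclusions of (A.3), of sections L and
C, of (S.5) and of (P.3) are essentially known ([PV], [DIM], [DK1],
[DK3], and work of O'Grady); we include direct proofs. The statements we
believe to be new are (S.2), (S.3), and the appearance of $G(3,6)$ in
(P.1).

\sect{A. Lagrangian subspaces, the fourfold $W$,\\
and the moduli space $\cX$.}

\pt{A.0} In this section we describe $\cX$ by linear algebra, and we
prove two lemmas common to the line and the conic transformations.

\pt{A.1} {\it Notation.}

Let $V=\CC^6$ and $\fg=\mathfrak{sl}(V)$. Give $E=\wedge^3V$ the
symplectic form $\omega(a,b)=a\wedge b$. For nonzero $v\in V$ and
$f\in V^*$, let $\iota_f$ be the contraction, and put
\[
L_v=\{a: v\wedge a=0\},\quad L_f=\{a:\iota_fa=0\},\quad
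q_{v,f}(a,b)=\omega(v\wedge\iota_fa,\,b).
\]
The spaces $L_v$ and $L_f$ are Lagrangian, and $q_{v,f}$ is symmetric on
every Lagrangian. The quadrics $q_{v,f}(a,a)$ span the space
\[
I=\{\omega(\xi a,a):\xi\in\fg\}\cong\fg ,
\]
which generates the ideal of $G(3,V)\subset\PP(E)$.

Let $\Gamma\subset Sp(E)$ be generated by $SL(V)$ and the Hodge star
$*$. It preserves $G(3,V)$, and $\Gamma/\{\pm1\}=\Aut\fg$. The star
exchanges the roles of $V$ and $V^*$, so each statement below has a
dual.

Let $\cL$ be the set of Lagrangians $A\subset E$ with
$\PP(A)\cap G(3,V)=\emptyset$. It is a dense open subset of the
Lagrangian Grassmannian, of dimension $55$. Its tangent space at $A$ is
$\Sym^2A^*$, and the tangent space to the orbit $\Gamma A$ is
$I_A:=I|_A$.

For $A\in\cL$ put $K_v=A\cap L_v$ and $K_f=A\cap L_f$, and define
\begin{align*}
X_f&=\{q_{v,f}=0\mbox{ for all }v\}\subset\PP(A/K_f),&
S_A&=\{[f]:\dim K_f=2\},\\
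X_v&=\{q_{v,f}=0\mbox{ for all }f\}\subset\PP(A/K_v),&
\overline S_A&=\{[v]:\dim K_v=2\}.
\end{align*}

Given $f$, put $V_5=\ker f$ and $G=G(2,V_5)$, and let $U_p\subset V_5$
be the plane corresponding to $p\in G$. Choose $e$ with $f(e)=1$ and
write $a=e\wedge x+y$, where $x=\iota_fa\in\wedge^2V_5$ and
$y\in\wedge^3V_5=\wedge^2V_5^*$. Regard $x,y$ as skew $5\times5$
matrices. According to
$\fg\cong V_5\oplus\mathfrak{gl}(V_5)\oplus V_5^*$, the space $I$ is
spanned by
\begin{equation}\label{gens}
\Pf_i(x),\qquad (xy)_{ij},\qquad \Pf_i(y),
\end{equation}
where $\Pf_i$ are the five signed $4\times 4$ Pfaffians. The map
$\iota_f$ identifies $A/K_f$ with $K_f^\perp\subset\wedge^2V_5$. The
quadrics $q_{v,f}$ with $v\in V_5$ are the Pfaffians
$\pm v\wedge x\wedge x$. Hence
$X_f=G\cap\PP(K_f^\perp)\cap\{q_{e,f}=0\}$.

\pt{A.2} {\it The dictionary.} We quote two results.

{\bf (i)} [DK1, Theorems 3.10 and 3.16]. {\sl The rule
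$(A,[f])\mapsto X_f$ is a bijection from the $SL(V)$-orbits of pairs
with $A\in\cL$, $[f]\in S_A$ onto $\cX$. If $A\in\cL$ and $K_f=0$, then
$X_f$ is a smooth fivefold.}

{\bf (ii)} (O'Grady; see [DK1, Theorem B.2]). {\sl For $A\in\cL$, the
set $Y_A=\{[v]:K_v\ne0\}$ is an irreducible sextic hypersurface, and
$S_A$, $\overline S_A$ are irreducible surfaces. For general $A$, all
$K_v$ and $K_f$ have dimension at most $2$.}

\pt{A.3} {\bf Lemma.} {\sl All members of $\cX$ are quadric sections of
one smooth fourfold $W=G\cap\PP^7$. The group $\Aut W$ has dimension $8$
and has a dense orbit in $W$. Two smooth members of
$|\cO_W(2)|=\PP^{30}$ are isomorphic if and only if they lie in one
orbit of $\Aut W$.}

\pf The pencil $K_f$ of skew forms on $V_5$ has constant rank $4$,
because $A$ contains no decomposable vector. This makes $W$ smooth. By
Kronecker's normal form, every such pencil is equivalent to
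$\langle x_{03}-x_{14},\,x_{04}-x_{23}\rangle$. These pencils form an
open subset of $G(2,10)$, so the stabilizer of $W$ in $PGL(V_5)$ has
dimension $24-16=8$.

The subspaces $U_3=\langle e_0,e_1,e_2\rangle$ and
$U_2=\langle e_3,e_4\rangle$ are isotropic for the pencil. A general
point of $W$ is the graph of a map $u:U_2\to U_3$. Then $1+u$ preserves
each form of the pencil and carries $U_2$ to this point. So there is a
dense orbit.

Let $Z$ be $W$ or a smooth quadric section of $W$. The quadrics through
$Z$ which are singular at $p\in Z$ form a $2$-dimensional space. It
consists of the Pfaffians $v\wedge x\wedge x$ with $v\in U_p$. An
isomorphism $\phi:Z\to Z'$ is linear, so it acts on quadrics. It
therefore induces $g\in PGL(V_5)$ with $gU_p=U_{\phi(p)}$. Thus
$\phi=g|_Z$, and $g$ preserves the span $\PP^7$, hence $W$. \qed

\pt{A.4} {\bf Lemma.} {\sl Let $A,L,L'$ be Lagrangians. Put
$N=A\cap(L+L')$ and $K=(A\cap L)+(A\cap L')$. For $a,b\in N$, write
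$a=z-z'$ with $z\in L$, $z'\in L'$, and set
$\kappa(a,b)=\omega(z,b)=\omega(z',b)$.

{\bf (i).} $\dim N=10-\dim(L\cap L')+\dim(A\cap L\cap L')$, and $\kappa$
is a symmetric form on $N$ with radical $K$.

{\bf (ii).} The inverse forms
$\delta(L,L')=\kappa^{-1}\in\Sym^2(N/K)$ satisfy
\[
\delta(L,L')+\delta(L',L'')=\delta(L,L'')
\]
in $\Sym^2\big(A/(A\cap L+A\cap L'+A\cap L'')\big)$.

{\bf (iii).} Let $L=L_f$ and $f(e)=1$. If $L'=L_v$ with $f(v)=0$, or
$L'=L_{f'}$ with $f'(e)=0$, then $\kappa=-q_{e,f}|_N$.}

\pf Since $L+L'=(L\cap L')^\perp$, the dimension formula holds and
$\kappa$ is well defined. Expanding $\omega(a,b)=0$ shows that $\kappa$
is symmetric, and $K$ clearly lies in its radical.

Let $\lambda\in(A/K)^*$. As $\lambda$ vanishes on $A\cap L$ and on
$A\cap L'$, there are $z\in L$ and $z'\in L'$ with
$\omega(z,\cdot)|_A=\omega(z',\cdot)|_A=\lambda$. Then $z-z'\in N$ and
$\kappa(z-z',\cdot)=\lambda|_N$. Hence the radical is exactly $K$, and
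$\delta(L,L')$ is the map $\lambda\mapsto z-z'$. This gives (ii).

In (iii) we may take $z'=-e\wedge\iota_fa$. \qed

\smallskip
If $f(v)=0$, then $L_f+L_v=\{a:v\wedge\iota_fa=0\}$ and
$\dim(L_f\cap L_v)=6$. So for $N=A\cap(L_f+L_v)$ the lemma gives
\begin{equation}\label{pts}
\begin{gathered}
\dim N=4+\dim(K_f\cap K_v),\\
\{p\in X_f:v\in U_p\}=\{\kappa=0\}\subset\PP(N/K_f).
\end{gathered}
\end{equation}

\pt{A.5} {\bf Lemma.} {\sl Let $X,X'\in\cX$ be non-isomorphic. Let
$C\subset X$ and $C'\subset X'$ be two lines, or two smooth conics.
Suppose that the projections from their spans map $X$ and $X'$
birationally onto the same threefold. Then the resulting map
$\phi:X\dashrightarrow X'$ is given by $|2H-3C|$ for lines, and by
$|3H-4C|$ for conics. It contracts exactly one surface, onto $C'$.}

\pf Let $d=\deg C$, and let $\widetilde X$ be the blow-up of $C$, with
exceptional divisor $D$. The threefold $X$ is cut out by quadrics and
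contains no plane. So $h=H-D=-K_{\widetilde X}$ is free and defines the
projection. The form $(D_1,D_2)=h\cdot D_1\cdot D_2$ on
${\rm Pic}\,\widetilde X$ satisfies
\[
(H,H)=10,\quad (H,D)=d,\quad (D,D)=-2,\quad (h,h)=8-2d .
\]
The same holds for $X'$.

On a common resolution of $\widetilde X$ and $\widetilde X'$, the
pull-backs of $h$ and $h'$ agree. The two ramification divisors are
therefore linearly equivalent. An effective exceptional divisor does not
move, so they are equal. Hence $\widetilde X$ and $\widetilde X'$ are
isomorphic in codimension one. This identifies their Picard groups, with
$h=h'$. By the projection formula it also identifies the two forms.

So $H'$ has the same square as $H$ and the same product with $h$. We
have $H'\ne H$, because $X'\not\cong X$. In rank $2$ this leaves only
the reflection
\[
H'=\frac{2(H,h)}{(h,h)}\,h-H=\frac{10-d}{4-d}\,h-H .
\]
It equals $2H-3D$ for $d=1$, and $3H-4D$ for $d=2$. The contracted
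surface is $D'=H'-h\neq D$. \qed

\sect{L. Line transformations.}

\pt{L.0} In sections L and C we fix $A\in\cL$ such that all $K_v$ and
$K_f$ have dimension at most $2$, and we fix $[f]\in S_A$. Here we show
that every line on $X_f$ leads to one of the threefolds $X_v$.

\pt{L.1} {\bf Proposition.} {\sl The threefold $X_f$ contains lines. For
each line $l\subset X_f$ there are $[v]\in\overline S_A$ and a line
$l'\subset X_v$ such that the projections from $l$ and $l'$ map $X_f$
and $X_v$ birationally onto the same threefold.}

\pf Along a line in $G$, the planes $U_p$ have a common vector
$v\in V_5$. By (\ref{pts}), the lines on $X_f$ with common vector $v$
are the $\PP(B/K_f)$, where $B\subset N=A\cap(L_f+L_v)$ is a
$4$-dimensional $\kappa$-isotropic subspace containing $K_f$. A maximal
isotropic subspace of $N$ contains the radical $K_f+K_v$. Its dimension
is the integer part of
\[
\tfrac12\big(\dim N+\dim(K_f+K_v)\big)=3+\tfrac12\dim K_v .
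\]
So $B$ exists if and only if $[v]\in\overline S_A$, and then
$B\supset K_v$. The projective surface $\overline S_A$ meets $\PP(V_5)$,
so lines exist. Given $l=\PP(B/K_f)$, the dual of (\ref{pts}) shows that
$l'=\PP(B/K_v)$ is a line on $X_v$.

Both projections take values in $\PP(A/B)=\PP^5$. They are generically
finite, since $h^3=6$. Their fibers are linear, since on a plane through
the line each defining quadric is the equation of the line times a
linear form. So both are birational onto their images. It remains to
show that the first image lies in the second.

Let $a\in A\setminus B$ represent a point $p=\iota_fa$ of $X_f$. The
equations of $X_f$ say that $a\wedge p=0$. Consider the equations
$q_{v,g}$, $g\in V^*$, of $X_v$ on the plane
$\Pi=\PP((\CC a+B)/K_v)\supset l'$. We claim that $q_{v,g}$ vanishes on
$\Pi$ when $g\in U_p^\perp$.

Indeed, $\iota_f\iota_ga=-\iota_gp=0$, so $\iota_ga\in\wedge^2V_5$. For
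$b\in B$ we have $v\wedge b\in\wedge^4V_5$. Thus $q_{v,g}(a,b)$ lies in
$\wedge^6V_5=0$. Also $q_{v,g}(a,a)=0$, because
\[
\iota_f(v\wedge\iota_ga\wedge a)=-v\wedge\iota_ga\wedge p
=-v\wedge\iota_g(a\wedge p)=0 .
\]

Since $U_p^\perp$ has codimension $2$ in $V^*$, only two equations
remain on $\Pi$. Each is the equation of $l'$ times a linear form, and
the two linear forms have a common zero. If this zero is off $l'$, it is
a point of $X_v$. If it is on $l'$, then $\Pi$ is tangent to $X_v$
there. In both cases the blow-up of $X_v$ along $l'$ has a point over
$[a]\in\PP(A/B)$. \qed

\sect{C. Conic transformations.}

\pt{C.0} We show that each further point $[f']\in S_A$ gives two conics
on $X_f$, and that for general $f'$ both lead to $X_{f'}$.

\pt{C.1} {\it The two conics.}

Let $[f']\ne[f]$ and $V_4=\ker f\cap\ker f'$. All vectors of
$L_f\cap L_{f'}=\wedge^3V_4$ are decomposable, so this space meets $A$
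trivially. By (A.4),
\[
N=A\cap(L_f+L_{f'})=\ker(\iota_{f'}\iota_f:A\to V_4)
\]
has dimension $6$, and the radical of $\kappa$ is $K=K_f\oplus K_{f'}$.

Suppose that $[f']\in S_A$. Then $\dim N/K=2$, and
$\delta(L_f,L_{f'})=o_1o_2$, where $o_1,o_2$ span the two isotropic
lines of $N/K$. Put $B_i=K+\CC o_i$. The Pfaffians $q_{u,f}$ with
$u\in V_4$ vanish on $N$. Together with (A.4)(iii), this shows that all
$q_{u,f}$ with $u\in\ker f'$ vanish on the plane $\PP(B_i/K_f)$. No
other equation of $X_f$ does, since $X_f$ contains no plane. So the
plane meets $X_f$ in a conic $c_i$, and {\it $c_i$ determines $[f']$}.
Moreover
\[
X_f\cap G(2,V_4)=X_f\cap\PP(N/K_f)=c_1\cup c_2 .
\]
Two conics related in this way are called {\it involutive}. In the same
way we get conics $c'_i\subset X_{f'}$ spanning $\PP(B_i/K_{f'})$.

\pt{C.2} {\bf Lemma.} {\sl Outside a family of dimension at most $1$,
every conic on $X_f$ is smooth and arises as in (C.1).}

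\pf Every conic in $G$ lies in some $G(2,V_4)$, and the planes in $W$
form a $1$-dimensional family [DIM, \S\S3.1, 3.3]. Take a conic whose
plane is not in $W$. The equations of $X_f$ vanishing on this plane form
a hyperplane $\ker f'\subset V$, which contains $V_4$ and differs from
$V_5$. The plane then gives a $5$-dimensional isotropic subspace of the
$6$-dimensional space $N$. So the radical $K_f\oplus K_{f'}$ has
dimension at least $4$. Hence $[f']\in S_A$, and the conic is $c_1$ or
$c_2$.

Now consider singular conics. Lines have anticanonical degree $1$, so
they do not cover $X_f$. As there is no plane, they form a family of
dimension at most $1$. A line supports at most one double conic, because
its normal bundle has degree $-1$ and cannot contain $\cO(1)^{2}$.

A $2$-dimensional family of line pairs would give two curves of lines,
each line of the first meeting each line of the second. Then $X_f$ would
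contain a plane, a quadric or a cone. A cone lies in the tangent $\PP^3$
at its vertex, so it has degree at most $2$, since $X_f$ is cut out by
quadrics. But the degree of a surface in $X_f$ is divisible by $10$.
\qed

\pt{C.3} {\bf Proposition.} {\sl For general $[f']\in S_A$ and $i=1,2$,
the projections from the planes of $c_i$ and $c_i'$ map $X_f$ and
$X_{f'}$ birationally onto the same threefold in $\PP(A/B_i)=\PP^4$.}

\pf We may take $i=1$. The hypersurface $Y_A\cap\PP(V_5)$ contains only
finitely many $3$-spaces, and each $V_4$ comes from a line of points
$[f']$. So $\PP(V_4)\not\subset Y_A$ for general $f'$.

Let $v\in V_4$ be general. Then $K_v=0$, and $v$ lies in no $U_p$ with
$p$ on one of the four conics. By (\ref{pts}), exactly two points
$p_1,p_2\in X_f$ satisfy $v\in U_p$, and $\delta(L_f,L_v)=p_1p_2$ for
suitable representatives. These points lie outside $\PP(N/K_f)$. They
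form the fiber over $[v]$ of the map $p\mapsto U_p\cap V_4$, which is
the linear projection
\[
X_f\dashrightarrow\PP(A/N)=\PP(V_4).
\]
This projection thus has degree $2$, and it factors through
$\PP(A/B_1)$. Define $p'_1,p'_2\in X_{f'}$ in the same way. By
(A.4)(ii),
\[
p_1p_2-p'_1p'_2=o_1o_2\qquad\mbox{in }\Sym^2(A/K).
\]
Modulo $o_1$ this reads $p_1p_2=p_1'p_2'\neq0$. So the two pairs of
points have the same image in $\PP(A/B_1)$, and hence so do the two
threefolds.

Suppose $p_1$ and $p_2$ had the same image, say
$p_2=\alpha p_1+\beta o_1$ with $\alpha\ne0$. The vectors $p_1,o_1,o_2$
are independent, so
$p_1'p_2'=\alpha p_1^2+o_1(\beta p_1-o_2)$ would have rank $3$. This is
impossible. Therefore both projections are birational. \qed

\sect{S. Syzygies.}

\pt{S.0} In this section we show that the abstract vector space $A$,
together with the quadrics $I_A$ on it, determines $A\subset E$ up to
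$\Gamma$.

\pt{S.1} {\it The ring $R_A$ and its Koszul homology.}

The homogeneous coordinate ring ${\cal R}$ of $G(3,V)$ is Gorenstein of
dimension $10$, with canonical module ${\cal R}(-6)$. For $A\in\cL$, the
ten linear equations of $A$ have no common zero on $G(3,V)$. So they
form a regular sequence in ${\cal R}$. Hence
\[
R=R_A=\Sym A^*/(I_A)
\]
is an Artinian Gorenstein ring with socle in degree $10-6=4$. That is,
$\dim R_4=1$ and the pairings $R_i\times R_{4-i}\to R_4$ are perfect.

Let $T=\bigoplus T_{i,k}$ be the homology algebra of the Koszul complex
$\wedge^\bullet E^*\otimes{\cal R}$. Here $T_{i,k}$ is the space of
$i$-th syzygies of degree $k$. Because we divide by a regular sequence
of linear forms, the restriction
\[
\wedge^\bullet E^*\otimes{\cal R}\longrightarrow
\wedge^\bullet A^*\otimes R_A
\]
is a quasi-isomorphism of differential graded algebras. So {\it the
Koszul homology algebra of $R_A$ is $T$, for every $A\in\cL$.}

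On $T_{1,2}=I$ this identification is the restriction $I\to I_A$, which
is therefore bijective. It follows that $R$ has Hilbert function
$(1,10,20,10,1)$, and that the stabilizer of $A$ in $\Gamma$ is finite.
The space of linear syzygies has dimension
\[
\dim T_{2,3}=35\cdot10-(220-10)=140 .
\]

\pt{S.2} {\bf Lemma.} {\sl Every automorphism of the bigraded algebra
$T$ acts on $T_{1,2}=\fg$ by an element of $\CC^*\cdot\Aut\fg$.}

\pf We first find $s\in T_{2,3}$ whose annihilator in $T_{1,2}$ is
neither $0$ nor $T_{1,2}$. The maps
\[
\wedge^2V_5\xrightarrow{\ e\wedge\ }E\xrightarrow{\ \iota_f\ }\wedge^2V_5
\]
preserve the cones of decomposable vectors, and their composition is the
identity. So the Koszul homology $T'$ of $G(2,5)$ is a subalgebra of
$T$. The ring of $G(2,5)$ is Gorenstein with Betti numbers $1,5,5,1$. By
the duality of Avramov--Golod [BH, Theorem 3.4.5], the product
$T'_{1,2}\times T'_{2,3}\to T'_{3,5}=\CC$ is a perfect pairing of
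$5$-dimensional spaces. Any nonzero $s\in T'_{2,3}$ will do.

Let $\mathfrak d$ be the Lie algebra of derivations of $T$ preserving
the bidegree. It contains $\fg$, so it is irreducible on $T_{1,2}$, and
its radical acts there by scalars. Choose a Levi subalgebra containing
$\fg$. Write it as a sum of ideals $\mathfrak h\oplus\mathfrak k$, where
$\mathfrak k$ is the kernel of its action on $T_{1,2}$. Then
$\ad\fg\subset\mathfrak h\subset\mathfrak{sl}(T_{1,2})$. We claim that
$\mathfrak h=\ad\fg$.

The algebra $\mathfrak h$ is simple. Otherwise $T_{1,2}$ would be a
tensor product $\CC^5\otimes\CC^7$, and $\fg$ would act trivially on
$\CC^5$, contrary to irreducibility. By Weyl's dimension formula, the
simple Lie algebras of rank at least $5$ with an irreducible module of
dimension $35$ are
\[
\mathfrak{sl}_6,\qquad
\mathfrak{sl}_7\ (\mbox{on }\wedge^3\CC^7\mbox{ or its dual}),\qquad
\mathfrak{so}_{35},\qquad\mathfrak{sl}_{35}.
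\]
Any $\mathfrak{sl}_6\subset\mathfrak{sl}_7$ kills a vector of $\CC^7$,
so it is reducible on $\wedge^3\CC^7$. This excludes $\mathfrak{sl}_7$.

Suppose $\mathfrak h$ is $\mathfrak{so}_{35}$ or $\mathfrak{sl}_{35}$.
Its only nontrivial irreducible modules of dimension at most $140$ are
$T_{1,2}$ and $T_{1,2}^*$. So a nontrivial $\mathfrak h$-isotypic
component of $T_{2,3}$ is $T_{1,2}\otimes M$ or $T_{1,2}^*\otimes M$,
where $M$ is a $\mathfrak k$-module of dimension at most $4$. The
algebra $\fg$ acts trivially on such an $M$, so the component is a sum
of adjoint $\fg$-modules. But $-1\in SL(V)$ acts by $+1$ on the adjoint
module, and by $(-1)^3$ on $T_{2,3}$. Hence $\mathfrak h$ kills
$T_{2,3}$. Since it acts by derivations, it preserves the annihilator of
$s$. This contradicts irreducibility and proves the claim.

Thus $\ad\fg$ is the derived algebra of the image of $\mathfrak d$ in
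$\mathfrak{gl}(T_{1,2})$. Every automorphism of $T$ normalizes it. By
Schur's lemma, its normalizer is $\CC^*\cdot\Aut\fg$. \qed

\pt{S.3} {\bf Theorem.} {\sl Let $A,A'\in\cL$, and let $\phi:A\to A'$ be
a linear isomorphism with $\phi^*I_{A'}=I_A$. Then $A'\in\Gamma A$.}

\pf By (S.1), $\phi$ induces an automorphism $\theta$ of $T$, and
$\phi^*(q|_{A'})=\theta(q)|_A$ for $q\in I$. By (S.2), $\theta$ acts on
$I$ as a scalar times an element of $\Gamma$. After moving $A$ by this
element and rescaling $\phi$, we have
\[
q(\phi(a))=q(a)\qquad\mbox{for all }q\in I,\ a\in A .
\]
Choose $f$ with $A\cap L_f=A'\cap L_f=0$. Then $A$ and $A'$ are the
graphs $y=dQ(x)$ and $y=dQ'(x)$, for quadratic forms $Q,Q'$ on
$\wedge^2V_5$.

In the coordinate $x$, the map $\phi$ fixes each $\Pf_i(x)$. So it
preserves $G(2,V_5)$ and equals $\wedge^2g$ for some $g\in GL(V_5)$.
Fixing the Pfaffians means that $\wedge^4g=1$. Thus $g$ is a scalar with
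$g^4=1$, and $\phi=\pm1$. Finally, the quadric $\langle x,y\rangle\in I$
restricts to $2Q$ and $2Q'$. Hence $Q=Q'$ and $A=A'$. \qed

\pt{S.4} {\bf Lemma.} {\sl Let $A\in\cL$. If $R_1=R^+\oplus R^-$ and
$R^+R^-=0$ in $R$, then $R^+=0$ or $R^-=0$.}

\pf The subspace $(R^+)^2\cap(R^-)^2$ of $R_2$ is killed by $R_1$, so it
is zero. Hence $I_A$ is spanned by the mixed products, by quadrics in
$R^+$ alone, and by quadrics in $R^-$ alone. Since $R$ is defined by
quadrics, the ideals generated by $R^+$ and $R^-$ meet only in $0$. But
every nonzero ideal contains $R_4$. \qed

\pt{S.5} {\bf Corollary.} {\sl For general $A$, the stabilizer of $A$ in
$\Gamma$ is $\{\pm1\}$. Consequently the threefolds $X_f$ and $X_v$, for
$[f]\in S_A$ and $[v]\in\overline S_A$, are pairwise non-isomorphic.}

\pf Let $\gamma$ stabilize a general $A$; it has finite order. By
Rosenlicht's theorem, invariant rational functions give coordinates
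transverse to the orbit at $A$. So $\gamma$ acts trivially on the normal
space $\Sym^2A^*/I_A=R_2$.

Every eigenvector of $\gamma$ in $R_1$ occurs in a nonzero product of
three eigenvectors. The pairwise products of their eigenvalues are $1$,
so each eigenvalue is $\pm1$. The product of the two eigenspaces is
zero, because $\gamma$ acts on it by $-1$. By (S.4), $\gamma|_A=\pm1$.
So $\gamma$ is trivial on $I_A\cong\fg$, and $\gamma=\pm1$.

The last statement follows from (A.2)(i), because the $X_v$ of $A$ are
the $X_f$ of $*A$. \qed

\sect{P. Periods.}

\pt{P.0} We compute the differential of the period map on fivefolds,
which are hypersurfaces in $G$, and then pass to threefolds.

Fix $f$, and let $\cU\subset\cL$ be the open set where $K_f=0$. A point
$A\in\cU$ is a graph $y=dQ(x)$. It defines the smooth fivefold
$Z=G\cap\{Q=0\}$, and we identify $A$ with $\wedge^2V_5$. One has
$H^5(Z,\CC)=H^{3,2}\oplus H^{2,3}$, of dimension $20$
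[DK2, Proposition 3.1]. So the intermediate jacobian of $Z$ defines a
morphism $\wp:\cU\to\cA$. We write
\[
d\wp_A:\Sym^2A^*\longrightarrow(\Sym^2H^{3,2})^*
\]
for the differential of a local lift of $\wp$ to the Siegel space.

\pt{P.1} {\bf Proposition.} {\sl For $A\in\cU$ there are an isomorphism
$A^*\cong H^{3,2}(Z)$ and a linear form $\tau$ on $R_4$ such that
\[
d\wp_A(\dot Q)(\lambda\mu)=\tau(\dot Q\lambda\mu)\qquad
\mbox{for }\dot Q\in\Sym^2A^*,\ \lambda,\mu\in A^* .
\]
In particular $d\wp_A$ kills $I_A$. If $d\wp_A\ne0$, it has rank $20$,
and the annihilator of its image is $I_A$.}

\pf Let $\Omega$ generate $H^0(K_G(5))$. For a linear form $\lambda$ and
a cubic form $\Phi$ on $A$, define classes in $H^5(Z,\CC)$ by
\[
[\lambda]={\rm Res}\,\frac{\lambda\,\Omega}{Q^3},\qquad
[\Phi]={\rm Res}\,\frac{\Phi\,\Omega}{Q^4}.
\]
The filtration by order of pole gives the exact sequence
\[
0\to\Omega_G^4(\log Z)\to\Omega_G^4(Z)\to
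\frac{\Omega_G^5(2Z)}{\Omega_G^5(Z)}\to
\frac{\Omega_G^6(3Z)}{\Omega_G^6(2Z)}\to0 .
\]
By Bott's theorem, $\Omega_G^4(2)$, $\Omega_G^5(2)$, $\Omega_G^5(4)$ and
$\Omega^6_G(4)$ have no cohomology (compare [DIM, \S3.7]). Also
$H^{4,2}(G)=H^{4,3}(G)=0$. So $\lambda\mapsto[\lambda]$ is an
isomorphism
\[
A^*=H^0(\cO_G(1))\cong H^2(\Omega_G^4(\log Z))\cong H^{3,2}(Z).
\]

The derivative of $[\lambda]$ in the direction $\dot Q$ is
$-3[\dot Q\lambda]$. Therefore
\[
d\wp_A(\dot Q)(\lambda\mu)=-3\int_Z[\dot Q\lambda]\cup[\mu].
\]
The left side is symmetric in $\lambda,\mu$. The right side depends only
on the cubic $\dot Q\lambda$ and on $\mu$. So this tensor is symmetric
in all four linear factors, and it is a linear form $\tau$ on
$\Sym^4A^*$. We must show that $\tau$ kills the multiples of the
quadrics (\ref{gens}).

The quadrics $\Pf_i(x)$ vanish on $G$, so their multiples have zero
residue.

On $A$, the entries of $xy$ span the derivatives $\xi Q$ of $Q$ along
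the vector fields $\xi\in\mathfrak{gl}(V_5)$. For traceless $\xi$, the
Lie derivative of $\lambda\Omega/Q^3$ is exact, which gives
$3[\lambda\cdot\xi Q]=[\xi\lambda]$. For scalar $\xi$ we use
$[\lambda Q]=[\lambda]$. In both cases $[\lambda\cdot\xi Q]$ lies in
$H^{3,2}$, so it pairs to zero with $[\mu]$.

Finally, put $k=(\Pf_i(y))_i\in V_5$. We show that each $x_{ij}k_l$ lies
in the ideal generated by the entries of $xy$, and we compute modulo
this ideal. A row $u\in V_5$ of $x$ satisfies $\iota_uy=0$. Hence
$\iota_u(y\wedge y)=0$, which says that $u\wedge k=0$. Thus
$x_{ij}k_l$ is symmetric in $j,l$ and skew in $i,j$. Such a tensor is
zero.

So $\tau$ factors through $R_4$. The last assertion holds because
$R_2\times R_2\to R_4$ is perfect. \qed

\pt{P.2} {\bf Corollary.} {\sl The map $\wp$ extends to an
$SL(V)$-invariant morphism $\wp:\cL\to\cA$, whose image has dimension
$20$.}

\pf For $A\in\cL$, the set of $g\in SL(V)$ with $gA\in\cU$ is Zariski
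open and nonempty, hence connected. On it $\wp(gA)$ is constant, because
$d\wp$ kills the tangent spaces to the orbits. This defines the
extension.

Since $H^5(G)=0$, the vanishing cycles of a Lefschetz pencil span
$H^5(Z)\ne0$. So the monodromy contains a transvection of infinite
order. A polarized abelian variety has a finite automorphism group, so
$\wp$ is not constant. By (P.1), its generic rank is $20$. \qed

\pt{P.3} {\bf Proposition.} {\sl If $A\in\cL$ and $[f]\in S_A$, then
$j(X_f)=\wp(A)$.}

\pf By invariance, we may assume that $f$ is the form fixed in (P.0).
Put $X=X_f$, and write $K_f=\langle\ell_1,\ell_2\rangle$, where the
$\ell_i$ are linear forms in $x$. For some quadratic form $Q$,
\[
A=\{(x,\,dQ(x)+k):\ \ell_1(x)=\ell_2(x)=0,\ k\in K_f\},
\]
and $X=G\cap\{\ell_1=\ell_2=Q=0\}$. As $t\to0$, the graph of
$d(Q+t^{-1}\ell_1\ell_2)$ tends to $A$. So $\wp(A)$ is the limit of the
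jacobians of the fivefolds
\[
Z_t=G\cap\{tQ+\ell_1\ell_2=0\}.
\]
The hyperplane sections $M_i=G\cap\{\ell_i=0\}$ are smooth and meet
transversally along $W$. Near $t=0$, the total space is singular only
along $X\times\{0\}$, where $t,Q,\ell_1,\ell_2$ are part of a coordinate
system. Blowing up the divisor $M_2\times\{0\}$ gives a semistable
family with central fiber $Z_0=M_1\cup_W{\rm Bl}_XM_2$.

Take integral cohomology modulo torsion. Since $H^5(W)=0$, restriction
maps $H^5(Z_0)$ onto
\[
\Lambda=H^5(M_1)\oplus H^5({\rm Bl}_XM_2).
\]
This unimodular lattice has $H^3(X)(-1)$, of rank $20$, as an orthogonal
summand. Both the restriction and the specialization
$H^5(Z_0)\to H^5(Z_t)$ preserve the cup-product forms, and $H^5(Z_t)$
has rank $20$. It follows that $\Lambda=H^3(X)(-1)$, that the two maps
have the same kernel, and that they induce an isometry
$\Lambda\cong H^5(Z_t)$.

Both maps are morphisms of mixed Hodge structures, for the limit
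structure on $H^5(Z_t)$ [PS, Chapter 11]. So the limit structure is pure
and equals $H^3(X)(-1)$. Hence the jacobians of the $Z_t$ tend to
$j(X)$. \qed

\sect{F. The fiber of the Griffiths map.}

\pt{F.0} By (P.2) and (P.3), $\cJ=\wp(\cL)$ is irreducible of dimension
$20$. We now close the circle of inclusions from (I.2).

\pt{F.1} {\bf Proposition.} {\sl The general fiber of $\wp:\cL\to\cJ$
lies in one orbit of $\Gamma$.}

\pf Every $SL(V)$-orbit meets $\cU$, so it is enough to consider points
of $\cU$. Add level $3$ structures, so that the moduli space of abelian
varieties becomes smooth. By generic smoothness, over a dense open
subset of its image the period map is a submersion onto that image, at
every point of the fiber.

Let $A,A'\in\cU$ lie over a general point of $\cJ$. An isomorphism of
their jacobians then identifies the images of $d\wp_A$ and $d\wp_{A'}$,
and these images are nonzero. Pass to their annihilators. By (P.1) we
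obtain an isomorphism $A'^*\cong A^*$ carrying $I_{A'}$ to $I_A$. Now
apply (S.3). \qed

\pt{F.2} {\bf Lemma.} {\sl Let $X\in\cX$ lie over a general point of
$\cJ$. Every smooth Fano threefold $X'$ which is birational to $X$ and
has $h^{2,1}=10$ has intermediate jacobian $j(X)$.}

\pf First, $j(X)$ is indecomposable. Otherwise, on a small open subset
of $\cU$, the periods would lie in a product of two smaller Siegel
spaces. This would give a nontrivial splitting $A^*=R^+\oplus R^-$ with
$R^+R^-$ annihilating the image of $d\wp_A$. That contradicts (P.1) and
(S.4).

Next, the general $j(X)$ is not a product of jacobians of curves. This
is the result by which Beauville proves irrationality
[B, Theorem 5.6(ii)]; see also [DM].

By Clemens--Griffiths [CG, \S3], the indecomposable factors of the
intermediate jacobian which are not jacobians of curves are birational
invariants. So $j(X)$ is a factor of the jacobian of $X'$. Both have
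dimension $10$. \qed

\pt{F.3} {\it The general fiber.}

\smallskip\noindent
{\sc Theorem.} {\sl The space $\cX$ has dimension $22$ and is birational
to $|\cO_W(2)|/\Aut W$, where $W$ is the prehomogeneous quintic fourfold
and $\dim\Aut W=8$. The image $\cJ$ of $j$ has dimension $20$. The fiber
of $j$ over a general $(J,\Theta)\in\cJ$ is the disjoint union of two
irreducible surfaces. Call either of them $F$, and the other
$\overline F$. Then:

{\bf (1).} For every $X$ in the fiber, $j^{-1}(J,\Theta)=Orb_{bir}(X)$.

{\bf (2).} For a general pair $(X_1,X_2)\in F\times F$, there are
exactly two conics $c\subset X_1$ such that $|3H-4c|$ maps $X_1$
birationally onto $X_2$, and they are involutive. Each of the two maps
contracts one surface, onto a conic $c'\subset X_2$, and its inverse is
given by $|3H-4c'|$.

{\bf (3).} For every $X\in F$ and every line $l\subset X$, the system
$|2H-3l|$ maps $X$ birationally onto a member of $\overline F$.}

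\pf The pairs $(A,[f])$ of (A.2)(i) depend on $55+2$ parameters and have
finite stabilizers. So $\dim\cX=57-35=22$. The statements about $W$ are
(A.3), and $\dim\cJ=20$ by (F.0).

Write $(J,\Theta)=\wp(A)$ with $A$ general, and put
\[
F=\{X_f:[f]\in S_A\},\qquad \overline F=\{X_v:[v]\in\overline S_A\}.
\]
By (A.2)(ii) and (S.5), these are disjoint irreducible surfaces in
$\cX$. Replacing $A$ by $*A$ exchanges them.

By (C.3), any two members of $F$ are birational to a general third one.
The same holds in $\overline F$, and (L.1) joins $F$ to $\overline F$.
So $F\cup\overline F\subset Orb_{bir}(X)$ for $X\in F$. By (P.3) and
(F.2), $Orb_{bir}(X)\subset j^{-1}(J,\Theta)$. By (P.3) and (F.1), the
Lagrangian of any member of this fiber is $SL(V)$-equivalent to $A$ or
to $*A$. Hence the fiber lies in $F\cup\overline F$. The three sets are
therefore equal, which proves the description of the fiber and (1).

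Statement (3) follows from (L.1), (S.5) and (A.5).

For (2), let $(X_1,X_2)=(X_f,X_{f'})$ be general. The conics $c_i$
determine $[f']$, and the conics $c'_i$ determine $[f]$. So all four are
smooth, by (C.2). By (C.3), (S.5) and (A.5), the system $|3H-4c_i|$ maps
$X_1$ birationally onto $X_2$ and contracts one surface, onto $c_i'$.
Its inverse is given by $|3H-4c_i'|$.

By (C.2), this description covers all conics on $X_f$ outside a family
of dimension at most $1$. Such a family cannot produce the general
member of $F$. Each of the other conics belongs to some $[f'']\in S_A$
and produces $X_{f''}$. By (S.5), this is $X_2$ only if $[f'']=[f']$. So
$c_1$ and $c_2$ are the only conics which produce $X_2$. \qed

\pt{F.4} {\bf Remark.} Smooth quartic double solids have $h^{2,1}=10$
and only $19$ moduli. So (F.2) and (F.3) recover the negative answer to
Tjurin's question given in [I] and [DIM]: the general $X\in\cX$ is not
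birational to any of them.

\bigskip
\centerline{\sc References}
\medskip
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[B] A. Beauville, {\it Vari\'et\'es de Prym et jacobiennes
interm\'ediaires.} Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 309--391.

[BH] W. Bruns, J. Herzog, {\it Cohen--Macaulay rings.} Cambridge Univ.
Press (1993).

[CaG] J. Carlson, P. Griffiths, {\it Infinitesimal variations of Hodge
structure and the global Torelli problem.} Journ\'ees de g\'eom\'etrie
alg\'ebrique d'Angers (1980), 51--76.

[CG] H. Clemens, P. Griffiths, {\it The intermediate Jacobian of the
cubic threefold.} Ann. of Math. 95 (1972), 281--356.

[D] R. Donagi, {\it Generic Torelli for projective hypersurfaces.}
Compositio Math. 50 (1983), 325--353.

[DIM] O. Debarre, A. Iliev, L. Manivel, {\it On the period map for prime
Fano threefolds of degree 10.} J. Algebraic Geom. 21 (2012), 21--59;
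arXiv:0812.3670.

[DK1] O. Debarre, A. Kuznetsov, {\it Gushel--Mukai varieties:
classification and birationalities.} Algebr. Geom. 5 (2018), 15--76.

[DK2] O. Debarre, A. Kuznetsov, {\it Gushel--Mukai varieties: linear
spaces and periods.} Kyoto J. Math. 59 (2019), 897--953.

[DK3] O. Debarre, A. Kuznetsov, {\it Gushel--Mukai varieties:
intermediate Jacobians.} \'Epijournal G\'eom. Alg\'ebrique 4 (2020),
Article 19.

[DM] O. Debarre, G. Mongardi, {\it Gushel--Mukai varieties with many
symmetries and an explicit irrational Gushel--Mukai threefold.}
arXiv:2101.01959.

[Gr] M. Green, {\it The period map for hypersurface sections of high
degree of an arbitrary variety.} Compositio Math. 55 (1985), 135--156.

[I] A. Iliev, {\it The fiber of the Griffiths map for the
non-hyperelliptic Fano threefolds of genus 6.} arXiv preprint (May
1995).

[IM] A. Iliev, L. Manivel, {\it Fano manifolds of degree ten and EPW
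sextics.} Ann. Sci. \'Ecole Norm. Sup. 44 (2011), 393--426.

[JLLZ] A. Jacovskis, X. Lin, Z. Liu, S. Zhang, {\it Categorical Torelli
theorems for Gushel--Mukai threefolds.} J. London Math. Soc. 109 (2024).

[PS] C. Peters, J. Steenbrink, {\it Mixed Hodge structures.} Springer
(2008).

[PV] J. Piontkowski, A. Van de Ven, {\it The automorphism group of
linear sections of the Grassmannians $G(1,N)$.} Doc. Math. 4 (1999),
623--664.

[RS] K. Ranestad, F.-O. Schreyer, {\it Varieties of sums of powers.}
J. reine angew. Math. 525 (2000), 147--181.

}
\end{document}
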